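\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\afrak}{{\mathfrak a}}
\newcommand{\bfrak}{{\mathfrak b}}
\newcommand{\gfrak}{{\mathfrak g}}
\newcommand{\kfrak}{{\mathfrak k}}
\newcommand{\nfrak}{{\mathfrak n}}
\newcommand{\slfrak}{{\mathfrak{sl}}}
\newcommand{\sofrak}{{\mathfrak{so}}}
\newcommand{\uqpk}{{U_q'(\mathfrak{k})}}
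\newcommand{\vep}{\varepsilon}

\begin{document}

\title[Orbit closures for braid group actions]{Orbit closures for braid group actions on coideal subalgebras at $q=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{17B37, 20F36, 34M56, 53D17}
\keywords{Braid groups, coideal subalgebras, Stokes matrices, symplectic leaves, isomonodromy}

\begin{abstract}
The coideal subalgebra attached to the Chevalley involution of a simple Lie algebra carries a braid group action. At $q=1$ it becomes a nonlinear action on a maximal unipotent group, which in type $A$ is Dubrovin's action on Stokes matrices. We describe the closures of all infinite orbits in types $A$, $D$, $E$. The orbit of an indecomposable point is either finite or Zariski dense in its symplectic leaf, and the general case reduces to this one. Analogous statements hold for bounded orbits in the classical topology and for invariant measures. As an application, we show that an indecomposable nonresonant solution of the isomonodromy equations of Frobenius manifold theory is either algebraic or has the largest possible transcendence degree.
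\end{abstract}

\maketitle

\section{Introduction}
Let $\gfrak$ be a complex simple Lie algebra and let $\kfrak$ be the fixed subalgebra of an involution. Letzter's coideal subalgebra $\uqpk$ of $U_q(\gfrak)$ \cite{Let99} admits a counterpart of Lusztig's braid group action. For $\uqpk=U_q'(\sofrak_n)$ this was discovered by Chekhov \cite{Che07} and by Molev and Ragoucy \cite{MR08}. Kolb and Pellegrini \cite{KP11} constructed such actions for several classes of involutions, among them the Chevalley involution of an arbitrary $\gfrak$. Their conjecture that an action exists for every involution was proved by Wang and Zhang \cite{WZ23}.

The action on $U_q'(\sofrak_n)$ has a geometric origin. At $q=1$ a suitable form of this algebra becomes the ring of functions on the space of upper unitriangular $(n\times n)$-matrices. These occur as Stokes matrices of Frobenius manifolds \cite{Dub96}, as Gram matrices of exceptional collections \cite{Bon04}, and as matrices of geodesic functions in Teichm\"uller theory \cite{Che07}. The braid group acts by analytic continuation, by mutation, and by mapping classes, respectively. In each setting one wants to know which relations hold along an orbit. The orbit remains in one congruence class of bilinear forms. In this paper we show that an infinite indecomposable orbit satisfies essentially no other relation.

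We treat the Chevalley involution for $\gfrak$ of type $A$, $D$, or $E$ and of rank at least two. Let $G$ be the simply connected group of $\gfrak$, let $U$ be a maximal unipotent subgroup, and let $g\mapsto g^t$ denote transposition. The $q=1$ limit of the action in \cite{KP11} is an action of the braid group $Br(\gfrak)$ on $U$, recalled in Section \ref{sec:prel}. The \emph{leaf} $\cL(u)$ of $u\in U$ is the connected component through $u$ of
\begin{align*}
  U\cap\{gug^t\,|\,g\in G\}.
\end{align*}
These sets are the symplectic leaves of a Poisson structure on $U$. We call $u$ \emph{indecomposable} if it does not lie in the subgroup of $U$ belonging to a proper root subsystem. For $\gfrak=\slfrak_n(\C)$ this means that the graph on $\{1,\dots,n\}$ with edges given by the nonzero entries $u_{ij}$ is connected.

\begin{thm}\label{thm:Zariski}
1) The $Br(\gfrak)$-orbit of an indecomposable point $u$ is either finite or a Zariski dense subset of the leaf $\cL(u)$.\\
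2) Let $Y\subseteq U$ be an irreducible closed subvariety of positive dimension which contains an indecomposable point. If $Y$ is stable under a subgroup of finite index in $Br(\gfrak)$, then $Y$ is a union of leaves.
\end{thm}

No genericity assumption is made on $u$ or on its leaf. Theorem \ref{thm:decomp} reduces the orbit closure of an arbitrary point to the indecomposable case.

The dichotomy persists in the classical topology. For a real point $u$, the \emph{real leaf} of $u$ is the connected component through $u$ of the set of real points of $\cL(u)$.

\begin{thm}\label{thm:real}
1) If the orbit of an indecomposable point $u$ is bounded and infinite, then $u$ is real and its orbit is a dense subset of its real leaf.\\
2) Let $\mu$ be an ergodic $Br(\gfrak)$-invariant Borel probability measure on the set of indecomposable points. Then either $\mu$ is carried by a finite orbit, or it is given by a smooth positive density on a bounded real leaf. Each real leaf carries at most one measure of the second kind.
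\end{thm}

In type $A$ the action is the nonlinear monodromy of a system of differential equations. Let $V$ be a skew-symmetric $(n\times n)$-matrix depending on distinct complex numbers $t_1,\dots,t_n$, and write $t=\mathrm{diag}(t_1,\dots,t_n)$. The system is
\begin{align}\label{eq:iso}
  \frac{\partial V}{\partial t_i}=[\,\ad(E_{ii})\,\ad(t)^{-1}V,\;V\,]\qquad\mbox{for $i=1,\dots,n$.}
\end{align}
Every semisimple Frobenius manifold gives rise to a solution \cite[Lecture 3]{Dub96}. A solution stays in one adjoint orbit $\cO$ of $SO_n(\C)$. It is called \emph{nonresonant} if no two eigenvalues of $V$ differ by a nonzero integer.

\begin{thm}\label{thm:trans}
Let $n\ge 3$ and let $V$ be a nonresonant solution of \eqref{eq:iso} with indecomposable Stokes matrix. Then the entries of $V$ generate a field of transcendence degree $0$ or $\dim\cO$ over $\C(t_1,\dots,t_n)$.
\end{thm}

In particular, if $V$ is a regular element of $\sofrak_n(\C)$ and the solution is not algebraic, then the transcendence degree is $\binom n2-\lfloor n/2\rfloor$.

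For $n=3$ and $n=4$ the space of Stokes matrices is closely related to the $SL_2$-character variety of a torus with one or two punctures, see \cite{FW24}. Orbit closures on $SL_2$-character varieties were studied by Previte and Xia \cite{PX02}, by Cantat and Loray \cite{CL09}, and by Golsefidy and Tamam \cite{GT25}. The paper \cite{CL09} also derives the irreducibility of the sixth Painlev\'e equation, of which \eqref{eq:iso} for $n=3$ is a special case. For larger $n$ these character varieties only account for matrices $u$ such that $u+u^t$ has rank at most four. Finite orbits in type $A$ were related to finite reflection groups by Dubrovin and Mazzocco \cite{DM00}, Stefanov \cite{Ste04}, and Michel \cite{Mic06}. To our knowledge, the closures of infinite orbits have not been determined before for Stokes matrices of arbitrary size, or in types $D$ and $E$.

Our starting point is an idea from the work of Goldman and Xia \cite{GX11} and from \cite{PX02}: a Dehn twist rotates the circles of a periodic flow, so a closed invariant set contains the circles on which the angle is irrational. The obstacle is that an orbit closure may lie inside the locus where some of the angles are constant and rational. We remove it by observing that the rotation by $\pi$ is a sign change given by a coroot. This forces the roots with constant angle to be orthogonal to those with varying angle, unless the corresponding coordinates vanish. The vanishing coordinates are then handled by means of the pure braid group. No case by case analysis is needed.

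We do not treat other involutions or root systems with two root lengths. Finite orbits are characterized in Proposition \ref{prop:finite}, but we do not list them in types $D$ and $E$.

In Section \ref{sec:prel} we describe the action on $U$, its flows and its leaves. Theorems \ref{thm:Zariski}, \ref{thm:real}, and \ref{thm:trans} are proved in Sections \ref{sec:Zariski}, \ref{sec:real}, and \ref{sec:iso}, respectively.

\section{Preliminaries}\label{sec:prel}
In this section $\gfrak$ may be any semisimple Lie algebra with simple factors of type $A$, $D$, or $E$. The action described here goes back to \cite{DKP92}, \cite{Dub96}, \cite{Boa02}, and the description of the leaves in type $A$ is due to Bondal \cite{Bon04}. We include proofs of the facts we need.

\subsection{The braid group action on $U$}
Let $\Phi$ be the root system, with simple roots $\{\alpha_i\,|\,i\in I\}$, root lattice $Q$, and Weyl group $W$ generated by the reflections $s_i$. We normalize $(\alpha,\alpha)=2$ for $\alpha\in\Phi$ and put $N=|\Phi^+|$. Fix a Chevalley basis with root vectors $e_\alpha$ such that $e_\alpha^t=e_{-\alpha}$. Transposition is an antiautomorphism which fixes the Cartan subalgebra pointwise. Let $\nfrak$ be the Lie algebra of $U$, and let $\bfrak\supset\nfrak$ and $\bfrak^-=\bfrak^t$ be the standard Borel subalgebras. We write
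\begin{align*}
  g*u=gug^t\qquad\mbox{for $g,u\in G$.}
\end{align*}
For $x\in\C$ define
\begin{align*}
  S_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
  A_x=\begin{pmatrix}-x/2&1\\-1&x/2\end{pmatrix},\qquad
  g_x=\frac x2+A_x=\begin{pmatrix}0&1\\-1&x\end{pmatrix}.
\end{align*}
One checks that
\begin{align}\label{eq:sl2}
  A_xS_x+S_xA_x^t=0,\qquad g_x=g_0S_x^{-1},\qquad g_x^t=g_0^{-1}S_x.
\end{align}
Let $\varphi_i:SL_2(\C)\rightarrow G$ be the homomorphism belonging to $\alpha_i$. Put $u_i(x)=\varphi_i(S_x)$ and $n_i=\varphi_i(g_0)$. The elements $n_i$ satisfy the braid relations and $n_i^t=n_i^{-1}$. They generate a finite group which permutes the $e_\alpha$ up to sign.

Let $x_i:U\rightarrow\C$ be the homomorphism with $x_i(u_i(x))=x$ which vanishes on all other root subgroups. Its kernel is normalized by the image of $\varphi_i$. For $u=u_i(x)u'$ with $u'\in\ker x_i$ define
\begin{align}\label{eq:sigma}
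  \sigma_i(u)=\varphi_i(g_x)*u=n_iu'n_i^{-1}\,u_i(x).
\end{align}
The second equality follows from \eqref{eq:sl2}. The map $\sigma_i$ preserves $x_i$ and is an automorphism of the variety $U$, defined over $\Q$.

Let $(i_1,\dots,i_N)$ be a reduced word for the longest element of $W$. Put $\dot w_k=n_{i_k}\cdots n_{i_1}$ and $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. The elements $v_k(y)=\dot w_{k-1}^{-1}u_{i_k}(y)\dot w_{k-1}$ form the root subgroup of $\beta_k$. Every $u\in U$ can be written uniquely as
\begin{align}\label{eq:PBW}
  u=v_1(y_1)\cdots v_N(y_N).
\end{align}
We call $y_1,\dots,y_N$ the \emph{coordinates} of $u$ for the given word, and we put $a_k=v_1(y_1)\cdots v_k(y_k)$.

\begin{lem}\label{lem:PBW}
For $k=1,\dots,N$ one has
\begin{align*}
  y_k=x_{i_k}(\sigma_{i_{k-1}}\cdots\sigma_{i_1}u),\qquad
  \sigma_{i_k}\cdots\sigma_{i_1}u=(\dot w_ka_k^{-1})*u.
\end{align*}
\end{lem}
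\begin{proof}
Assume the second formula for $k-1$. Abbreviate $\dot w=\dot w_{k-1}$ and $a=a_{k-1}$, and let $w$ be the image of $\dot w$ in $W$. Then
\begin{align*}
  \sigma_{i_{k-1}}\cdots\sigma_{i_1}u=\big(\dot w\,v_k(y_k)\cdots v_N(y_N)\,\dot w^{-1}\big)\big(\dot w\,(a^{-1})^t\,\dot w^{-1}\big).
\end{align*}
The right hand side is a product of root elements for the positive roots $w\beta_l$ with $l\ge k$ and $-w\beta_l$ with $l<k$. Among these only $w\beta_k$ equals $\alpha_{i_k}$. This gives the first formula. The second follows from $\varphi_{i_k}(g_{y_k})\dot w=n_{i_k}\dot w\,v_k(y_k)^{-1}$.
\end{proof}

The elements $\dot w_k$ and $a_k$ depend only on $u$ and on $s_{i_1}\cdots s_{i_k}\in W$. Hence the $\sigma_i$ satisfy the braid relations and define an action of $Br(\gfrak)$ on $U$. We use the same symbols for the generators of $Br(\gfrak)$, and we write $b\mapsto w_b$ for the projection onto $W$. Applying Lemma \ref{lem:PBW} to a word beginning with $(i,j,i)$ one obtains
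\begin{align}\label{eq:conj}
  x_j=\pm\, x_i\circ\sigma_j\sigma_i\qquad\mbox{if $(\alpha_i,\alpha_j)=-1$.}
\end{align}

The finite group $M=\mathrm{Hom}(Q,\{\pm1\})$ acts on $U$, with $\vep\in M$ multiplying $e_\alpha$ by $\vep(\alpha)$. By \eqref{eq:sigma} one has
\begin{align}\label{eq:signs}
  b\circ\vep\circ b^{-1}=w_b(\vep)\qquad\mbox{for $b\in Br(\gfrak)$ and $\vep\in M$.}
\end{align}

\subsection{Root functions and their flows}
For $s\in\C$ the formula
\begin{align*}
  \phi_i^s(u)=\varphi_i\big(\exp(sA_{x_i(u)})\big)*u
\end{align*}
defines a flow on $U$ which preserves $x_i$. Indeed, if $c=\varphi_i(\exp(sA_x))$ then \eqref{eq:sl2} gives $c*(u_i(x)u')=u_i(x)\,(c^t)^{-1}u'c^t$. The generator $\xi_i$ of this flow is a polynomial vector field with real coefficients.

We now transport these objects by the braid group. For a pair $\gamma=(i,b)\in I\times Br(\gfrak)$ define
\begin{align*}
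  x_\gamma=x_i\circ b,\qquad \sigma_\gamma=b^{-1}\sigma_ib,\qquad \xi_\gamma=b^*\xi_i,\qquad \alpha_\gamma=w_b^{-1}\alpha_i.
\end{align*}
Define also $\vep_\gamma\in M$ by $\vep_\gamma(\beta)=(-1)^{(\alpha_\gamma,\beta)}$. We call the $x_\gamma$ \emph{root functions}. By Lemma \ref{lem:PBW} the coordinate $y_k$ is a root function with root $\beta_k$. By \eqref{eq:signs} one has
\begin{align}\label{eq:homog}
  x_\gamma\circ\vep=\vep(\alpha_\gamma)\,x_\gamma\qquad\mbox{for $\vep\in M$.}
\end{align}

\begin{lem}\label{lem:flow}
Let $x=z+z^{-1}\neq\pm2$. The level set $\{x_\gamma=x\}$ carries an algebraic $\C^*$-action with the following properties.\\
1) Its orbits are the complex trajectories of $\xi_\gamma$. If $x\in(-2,2)$, then the orbits of the unit circle are the trajectories of $\xi_\gamma$ for real time.\\
2) The element $z$ acts as $\sigma_\gamma$ and the element $-1$ acts as $\vep_\gamma$. In particular, $\sigma_\gamma^2=\vep_\gamma$ on $\{x_\gamma=0\}$.
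\end{lem}
\begin{proof}
We may assume that $\gamma=(i,1)$. The matrix $A_x$ has eigenvalues $\pm(z-z^{-1})/2$, and these are imaginary if $x\in(-2,2)$. So $\{\exp(sA_x)\,|\,s\in\C\}$ is a maximal torus of $SL_2(\C)$. It contains $-1$ and the matrix $g_x$, which has eigenvalues $z^{\pm1}$. Identify the torus with $\C^*$ so that $g_x$ corresponds to $z$. Finally, $\varphi_i(-1)*u$ is the conjugate of $u$ by $\alpha_i^\vee(-1)$.
\end{proof}

We put $\cR=\{2\cos(\pi r)\,|\,r\in\Q\}$. Thus $x\in\cR$ if and only if $z$ is a root of unity.

\subsection{Leaves}
\begin{prop}\label{prop:leaf}
For $u\in U$ the variety $U\cap(G*u)$ is smooth of pure dimension $N-\dim G_u$, where $G_u$ is the stabilizer of $u$ under $*$. Its tangent space at $u$ is spanned by the vectors $\xi_\gamma(u)$.
\end{prop}
\begin{proof}
After right translation by $u^{-1}$, the tangent space of $G*u$ is the image of the map $\gfrak\rightarrow\gfrak$, $B\mapsto B+\Ad(u)B^t$. Let $\afrak_u$ be the preimage of $\nfrak$ under this map. If $B=h+f\in\bfrak^-$, with $h$ in the Cartan subalgebra and $f\in\nfrak^t$, then $B+\Ad(u)B^t\in 2h+f+\nfrak$. Hence $\bfrak^-$ is mapped isomorphically onto $\gfrak/\nfrak$. It follows that $U$ is transversal to $G*u$ and that $\dim\afrak_u=N$. This proves the first claim, and shows that the tangent space of the intersection is the image of $\afrak_u$.

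All flows preserve $U\cap(G*u)$. Fix a reduced word, and let $u(s)$ be the trajectory through $u$ of the vector field belonging to the coordinate $y_k$. By Lemma \ref{lem:PBW},
\begin{align*}
  u(s)=\Big(a_{k-1}(u(s))\;\dot w_{k-1}^{-1}\,\varphi_{i_k}\big(\exp(sA_{y_k})\big)\,\dot w_{k-1}\;a_{k-1}(u)^{-1}\Big)*u.
\end{align*}
Differentiating at $s=0$ shows that this vector field is the image of an element $B_k\in\afrak_u$ with
\begin{align*}
  B_k\equiv\pm\Ad(a_{k-1})e_{-\beta_k}\mod\bfrak.
\end{align*}
Pair $B_k$ with $\Ad(a_{l-1})e_{\beta_l}\in\nfrak$ under the Killing form, for $l\ge k$. Up to sign, the result is the pairing of $e_{-\beta_k}$ with $\Ad(a_{k-1}^{-1}a_{l-1})e_{\beta_l}$. The roots $\beta_k,\dots,\beta_N$ lie in a positive system in which $\beta_k$ is simple. So the pairing vanishes for $l>k$ and is nonzero for $l=k$. Hence $B_1,\dots,B_N$ are linearly independent and form a basis of $\afrak_u$.
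\end{proof}

It follows that each leaf is an irreducible variety on which the flows of the $\xi_\gamma$ act transitively. Likewise, the flows for real time act transitively on each real leaf. By \eqref{eq:sigma} the orbit of $u$ is contained in $U\cap(G*u)$.

\subsection{The relation to coideal subalgebras}\label{sec:coideal}
This subsection is not used in the proofs. For the Chevalley involution, $\uqpk$ is generated by the elements $B_i=F_i-K_i^{-1}E_i$. The automorphism $\tau_i$ of \cite[Theorem 3.3]{KP11} satisfies
\begin{align*}
  \tau_i(B_j)=B_jB_i-qB_iB_j,\qquad \tau_i^{-1}(B_j)=B_iB_j-qB_jB_i
\end{align*}
if $(\alpha_i,\alpha_j)=-1$, and it fixes the other generators. The braid group translates of the elements $(q^{-1}-q)B_i$ generate an integral form which specializes at $q=1$ to $\C[U]$, see \cite{MR08} for type $A$ and \cite{SZ25} in general. The bracket $(q-1)^{-1}[\cdot,\cdot]$ induces the Poisson structure studied in \cite{Uga99}, \cite{Bon04}, \cite{Boa01}, \cite{Xu03}. The generators specialize to the functions $x_i$, and $\{x_i,\cdot\}=2\xi_i$. For adjacent $i$ and $j$ the above formulas become
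\begin{align*}
  \tau_i^{\pm1}(x_j)=\tfrac12\big(x_ix_j\pm\{x_i,x_j\}\big)=x_j\circ\sigma_i^{\pm1},
\end{align*}
where the last equality reflects the relation $g_x^{\pm1}=x/2\pm A_x$. Thus $\tau_i$ specializes to $\sigma_i^*$, and by Proposition \ref{prop:leaf} our leaves are the symplectic leaves.

\section{Zariski closures of orbits}\label{sec:Zariski}
From now on $\gfrak$ is simple of rank at least two.

\subsection{Indecomposable points}
A \emph{subsystem} of $\Phi$ is a subset $\Psi$ which is stable under the reflections in its elements. If $\alpha,\beta\in\Psi$ and $\alpha+\beta$ is a root, then $\alpha+\beta=s_\alpha\beta\in\Psi$. So the root subgroups for $\Psi^+=\Psi\cap\Phi^+$ generate a closed subgroup $U_\Psi$. For any reduced word, $U_\Psi$ is defined by the vanishing of the coordinates $y_k$ with $\beta_k\notin\Psi$.

Let $\Psi(u)$ be the smallest subsystem with $u\in U_{\Psi(u)}$. It is generated by the roots of the nonzero coordinates of $u$. The point $u$ is indecomposable if and only if $\Psi(u)=\Phi$, and this is a Zariski open condition. By \eqref{eq:sigma} one has $\sigma_i(U_\Psi)=U_{s_i\Psi}$, so the condition is invariant under $Br(\gfrak)$.

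\begin{lem}\label{lem:notfixed}
An indecomposable point is not fixed by any $\vep_\gamma$. In particular, it is not a fixed point of any of the $\C^*$-actions of Lemma \ref{lem:flow}.
\end{lem}
\begin{proof}
The fixed set of $\vep_\gamma$ is $U_\Psi$ for $\Psi=\{\beta\in\Phi\,|\,(\alpha_\gamma,\beta)\mbox{ is even}\}$. This subsystem is proper because $\Phi$ is irreducible of rank at least two.
\end{proof}

\subsection{Saturated subvarieties}
Let $Y\subseteq U$ be an irreducible closed subvariety, or a connected real or complex analytic submanifold. We call $Y$ \emph{saturated} if $\xi_\gamma$ is tangent to $Y$ for every $\gamma$ such that $x_\gamma$ is not constant on $Y$. For a subvariety, tangency means that $\xi_\gamma$ preserves the ideal of $Y$. The Zariski closure of a saturated submanifold is irreducible and saturated. All three theorems of the introduction rest on the following result.

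\begin{prop}\label{prop:key}
Let $Y$ be saturated and of positive dimension, and assume that the Zariski closure of $Y$ contains an indecomposable point. Then no root function is constant on $Y$. Consequently, every $\xi_\gamma$ is tangent to $Y$.
\end{prop}
\begin{proof}
We may replace $Y$ by its Zariski closure. Suppose that $x_\gamma$ is not constant on $Y$. Then $Y$ is stable under the flow of $\xi_\gamma$, and the points with $x_\gamma\neq\pm2$ are dense in $Y$. By Lemma \ref{lem:flow} we obtain
\begin{align}\label{eq:stable}
  \sigma_\gamma Y=Y=\vep_\gamma Y\qquad\mbox{whenever $x_\gamma$ is not constant on $Y$.}
\end{align}

\emph{Step 1: No root function is a nonzero constant on $Y$.} Assume that $x_i\circ b$ is a nonzero constant. The subvariety $bY$ satisfies the same hypotheses as $Y$, so we may assume that $b=1$. Choose a reduced word with $i_1=i$ and define
\begin{align*}
  \Phi_0&=\{\beta_k\,|\,y_k\mbox{ is a nonzero constant on }Y\},\\
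  \Phi_1&=\{\beta_k\,|\,y_k\mbox{ is not constant on }Y\}.
\end{align*}
The set $\Phi_0$ contains $\alpha_i$, and $\Phi_1$ is nonempty because $\dim Y>0$. Let $\beta_k\in\Phi_1$ and $\beta_l\in\Phi_0$. By \eqref{eq:stable} and \eqref{eq:homog}, some automorphism of $Y$ multiplies $y_l$ by $(-1)^{(\beta_k,\beta_l)}$. As $y_l$ is a nonzero constant, $(\beta_k,\beta_l)$ is even. Two distinct positive roots have scalar product $0$ or $\pm1$. Hence $\Phi_0$ is orthogonal to $\Phi_1$, and the subsystem $\Psi$ generated by $\Phi_0\cup\Phi_1$ is reducible. Thus $\Psi\neq\Phi$. But $Y\subseteq U_\Psi$, which contradicts the existence of an indecomposable point in $Y$.

\emph{Step 2: Every braid preserves $Y$ up to signs.} By \eqref{eq:signs} the set
\begin{align*}
  H=\{b\in Br(\gfrak)\,|\,bY=\vep Y\mbox{ for some }\vep\in M\}
\end{align*}
is a subgroup. By Step 1, each $x_\gamma$ is either nonconstant or identically zero on $Y$. In the first case $\sigma_\gamma\in H$ by \eqref{eq:stable}. In the second case $\sigma_\gamma^2Y=\vep_\gamma Y$ by Lemma \ref{lem:flow}. So $H$ contains all conjugates of the elements $\sigma_i^2$, and hence it contains the kernel of $Br(\gfrak)\rightarrow W$.

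Fix a reduced word and define $\Phi_1$ as above. The coordinates with roots outside $\Phi_1$ vanish on $Y$. Since $Y$ contains an indecomposable point, $\Phi_1$ generates $\Phi$, and the reflections in the roots of $\Phi_1$ generate $W$. By \eqref{eq:stable} these reflections lie in the image of $H$. Therefore $H=Br(\gfrak)$.

\emph{Step 3: Conclusion.} Choose a root function $x_\delta$ which is not constant on $Y$. By \eqref{eq:conj} and the connectedness of the Dynkin diagram, every root function has the form $\pm x_\delta\circ b$ with $b\in Br(\gfrak)$. By Step 2 and \eqref{eq:homog}, the function $x_\delta$ is not constant on $bY$. Hence $x_\delta\circ b$ is not constant on $Y$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:Zariski}}
We begin with part 2). Let $x_\gamma$ be nonconstant on $Y$, and choose $m>0$ with $\sigma_\gamma^mY=Y$. As $\cR$ is countable, the points $p\in Y$ with $x_\gamma(p)\notin\cR$ are Zariski dense in $Y$. For such a point write $x_\gamma(p)=z+z^{-1}$. The powers of $z^m$ are Zariski dense in $\C^*$. By Lemma \ref{lem:flow}, the whole trajectory of $\xi_\gamma$ through $p$ lies in $Y$. So $\xi_\gamma$ maps the ideal of $Y$ to functions vanishing on a dense subset of $Y$, which means that $\xi_\gamma$ is tangent to $Y$.

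Thus $Y$ is saturated. By Proposition \ref{prop:key} it is stable under all flows, and by Proposition \ref{prop:leaf} it is a union of leaves.

For part 1), assume that the orbit of $u$ is infinite. The braid group permutes the irreducible components of the Zariski closure of the orbit transitively. Let $Y$ be a component containing $u$. Then $Y$ satisfies the hypotheses of part 2), so $\cL(u)\subseteq Y$. On the other hand, $Y$ lies in the closure of $U\cap(G*u)$, which has pure dimension $\dim\cL(u)$. Hence $Y$ is the closure of $\cL(u)$. By Proposition \ref{prop:key} and \eqref{eq:stable}, each $\sigma_i$ preserves $Y$. So the orbit is a dense subset of $Y\cap(G*u)=\cL(u)$. \qed

\subsection{Decomposable points}
Let $u\in U$ be arbitrary, and let $\Psi_1,\dots,\Psi_r$ be the irreducible components of $\Psi=\Psi(u)$. Then $U_\Psi$ is the direct product of the groups $U_{\Psi_k}$. Write $u=u^{(1)}\cdots u^{(r)}$ accordingly. Section \ref{sec:prel}, applied to $\Psi_k$, gives an action of the braid group $Br(\Psi_k)$ on $U_{\Psi_k}$, and $u^{(k)}$ is indecomposable in $U_{\Psi_k}$.

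Put $Y_k=\{u^{(k)}\}$ if the $Br(\Psi_k)$-orbit of $u^{(k)}$ is finite. This is always the case if $\Psi_k$ has rank one. Otherwise let $Y_k$ be the Zariski closure of the leaf of $u^{(k)}$ in $U_{\Psi_k}$.

\begin{thm}\label{thm:decomp}
The irreducible components of the Zariski closure of $Br(\gfrak)u$ are the translates $b(Y_1\cdots Y_r)$ for $b\in Br(\gfrak)$.
\end{thm}
\begin{proof}
Let $\Gamma_\Psi$ be the group of automorphisms of $U_\Psi$ generated by $Br(\Psi)=\prod_kBr(\Psi_k)$ and by the finite normal subgroup $M_\Psi$ of sign changes. It does not depend on the signs chosen in the Chevalley basis. By \eqref{eq:sigma} the map $\sigma_i:U_\Psi\rightarrow U_{s_i\Psi}$ is of one of two kinds.
\begin{enumerate}
\item If $\alpha_i\in\Psi$, then $\alpha_i$ is simple in $\Psi^+$, and $\sigma_i$ is the corresponding generator of $Br(\Psi)$.
\item If $\alpha_i\notin\Psi$, then $\sigma_i$ is conjugation by $n_i$. It maps $\Psi^+$ to $(s_i\Psi)^+$ and transports $\Gamma_\Psi$ to $\Gamma_{s_i\Psi}$.
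\end{enumerate}
The subgroup $\Lambda=\{b\,|\,w_b\Psi=\Psi\}$ has finite index in $Br(\gfrak)$ and acts on $U_\Psi$. The $n_i$ generate a finite group. So by (1) and (2), the image of $\Lambda$ lies in a group which contains $\Gamma_\Psi$ with finite index and normalizes $M_\Psi$.

Conversely, let $\beta$ be a simple root of $\Psi^+$ which is not simple in $\Phi^+$. Choose $i$ with $(\beta,\alpha_i)=1$. Then $\alpha_i\notin\Psi$, and $s_i\beta$ is a simple root of $(s_i\Psi)^+$ of smaller height. Hence steps of the second kind carry $\beta$ to a simple root of $\Phi^+$. It follows that every generator of $Br(\Psi)$ is induced, up to $M_\Psi$, by an element of $\Lambda$.

We conclude that the images of $\Lambda$ and $Br(\Psi)$ in the automorphism group of $U_\Psi$ are commensurable. If a group is replaced by a subgroup of finite index, then the closure of the orbit of $u$ is replaced by a union of some of its irreducible components. By Theorem \ref{thm:Zariski}, the only component of the closure of $Br(\Psi)u$ which contains $u$ is $Y_1\cdots Y_r$. It is therefore a component of the closure of $\Lambda u$, and hence of the closure of $Br(\gfrak)u$. The other components are its translates.
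\end{proof}

\begin{rema}
Let $q$ be a root of unity of odd order. Song and Zhang \cite{SZ26} identify the Frobenius centre of $\uqpk$ with the Poisson algebra of Subsection \ref{sec:coideal}, compatibly with the braid group actions. Theorem \ref{thm:decomp} therefore describes the Zariski closure of the set of Frobenius central characters obtained by twisting an irreducible representation with the automorphisms of \cite{KP11}.
\end{rema}

\section{Bounded orbits and invariant measures}\label{sec:real}
\subsection{Finite orbits}
\begin{prop}\label{prop:finite}
The orbit of an indecomposable point $u$ is finite if and only if $x_\gamma(u)\in\cR$ for all $\gamma$.
\end{prop}
\begin{proof}
If $x_\gamma(u)\notin\cR$ and $\sigma_\gamma^mu=u$ for some $m>0$, then the stabilizer of $u$ in $\C^*$ is infinite. So $u$ is a fixed point of $\C^*$, contradicting Lemma \ref{lem:notfixed}.

Conversely, assume that all values $x_\gamma(u)$ lie in $\cR$. The root functions are polynomials with rational coefficients in $y_1,\dots,y_N$. Hence their values at $u$ lie in one number field, and a number field contains only finitely many elements of $\cR$. The coordinates of every point of the orbit are among these values.
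\end{proof}

Together with Theorem \ref{thm:Zariski} this gives a condition which is easy to check.

\begin{cor}\label{cor:dense}
If one coordinate of an indecomposable point $u$ does not lie in $\cR$, then the orbit of $u$ is Zariski dense in $\cL(u)$.
\end{cor}

\begin{rema}
For $n\ge3$ let $u=(\chi(\cO(i),\cO(j)))_{i,j}$ be the Gram matrix of the standard exceptional collection on $\mathbb P^{n-1}$. It is indecomposable and $u_{12}=n\notin\cR$. The matrix $C=u(u^t)^{-1}$ is, up to sign, unipotent with a single Jordan block. An element of the Lie algebra of $G_u$ commutes with $C$, and this Lie algebra consists of the odd polynomials in $\log(\pm C)$. So $\dim G_u=\lfloor n/2\rfloor$. Mutations act on Gram matrices by \eqref{eq:sigma} up to signs. Hence the Gram matrices of the mutated collections have a Zariski closure of dimension $\binom n2-\lfloor n/2\rfloor$. For $n=3$ this is the density of Markov triples in the Markov surface.
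\end{rema}

\subsection{The proof of Theorem \ref{thm:real}.1)}
Let $K$ be the closure of the orbit of $u$ in the classical topology. Suppose that $x_\gamma(p)=z+z^{-1}$ with $|z|\neq1$ for some point $p$ of the orbit. The coordinates of $\sigma_\gamma^kp$ are Laurent polynomials in $z^k$, and they are bounded for $k\in\Z$. So they are constant, contradicting Lemma \ref{lem:notfixed}. Hence all root functions take values in $[-2,2]$ on $K$. In particular $u$ is real. Let $L$ be its real leaf.

If $p\in K$ and $x_\gamma(p)\notin\cR$, then the powers of $z$ are dense in the unit circle. By Lemma \ref{lem:flow} the real trajectory of $\xi_\gamma$ through $p$ then lies in $K$. By continuity we obtain the following statement.
\begin{enumerate}
\item[$(*)$] Let $\Sigma\subseteq K\cap L$ be a connected real analytic submanifold on which $x_\gamma$ is not constant. Then the real flow of $\xi_\gamma$ maps $\Sigma$ into $K\cap L$.
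\end{enumerate}

Among the connected real analytic submanifolds of $K\cap L$ which contain an indecomposable point, choose one of maximal dimension and call it $\Sigma$. By Proposition \ref{prop:finite} there is a $\gamma$ with $x_\gamma(u)\notin\cR$. The real trajectory of $\xi_\gamma$ through $u$ lies in $K\cap L$, and it is not a point by Lemma \ref{lem:notfixed}. Hence $\dim\Sigma>0$.

We claim that $\Sigma$ is saturated. Suppose that $x_\gamma$ is not constant on $\Sigma$ and that $\xi_\gamma$ is not tangent to $\Sigma$. By analyticity there is an indecomposable point of $\Sigma$ at which $\xi_\gamma$ is not tangent. Near this point the flow sweeps out a submanifold of dimension $\dim\Sigma+1$. It lies in $K\cap L$ by $(*)$, which contradicts maximality.

By Propositions \ref{prop:key} and \ref{prop:leaf}, the manifold $\Sigma$ is open in $L$, and no root function is constant on it. So the interior of $K\cap L$ in $L$ is nonempty. By $(*)$ this interior is stable under all real flows, and hence it equals $L$. Thus $L\subseteq K$.

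Finally, each $x_i$ takes a value in $(-2,2)$ at some point of $L$. By Lemma \ref{lem:flow}, the map $\sigma_i$ moves this point along a real trajectory. Since $\sigma_i$ permutes the real leaves, it preserves $L$. So the orbit of $u$ is a dense subset of $L$. \qed

\begin{rema}
There are many bounded orbits. Fix a faithful real representation of $G$ with an orthonormal weight basis in which transposition is matrix transposition. The real points $u\in U$ for which $u+u^t$ is positive definite form a bounded invariant neighbourhood of $1$ in $U(\R)$.
\end{rema}

\subsection{The proof of Theorem \ref{thm:real}.2)}
If $\mu$ has an atom, then by ergodicity it is carried by a finite orbit. Assume that $\mu$ has no atoms. By Proposition \ref{prop:finite} only countably many indecomposable points have a finite orbit. So almost every orbit is infinite.

Let $p$ be indecomposable with $x_\gamma(p)\notin[-2,2]$. As $k\rightarrow\infty$, the sequence $\sigma_\gamma^kp$ either tends to infinity or converges to a fixed point of $\C^*$. By Lemma \ref{lem:notfixed} the point $p$ is not recurrent. There are only countably many $\gamma$, so the Poincar\'e recurrence theorem shows that almost every orbit is bounded.

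By ergodicity, the closure of almost every orbit is the support of $\mu$. By part 1) it is also the closure of the real leaf containing the orbit. Real leaves are open in their closures, so two of them with the same closure coincide. Hence $\mu$ is carried by a single bounded real leaf $L$. Let $\cL$ be the leaf containing $L$.

Choose an irreducible closed subvariety $Y\subseteq U$ of minimal dimension with $\mu(Y)>0$. Distinct translates of $Y$ have the same measure and meet in null sets, so there are finitely many of them. Their union is closed and invariant, and it contains an indecomposable point of $L$ with infinite orbit. By Theorem \ref{thm:Zariski} it contains $\cL$. Hence all subvarieties of dimension less than $\dim\cL$ are null sets. No root function is constant on $\cL$, by Proposition \ref{prop:key}. Therefore $x_\gamma\notin\cR$ almost everywhere.

Let $f$ be a continuous function on the closure of $L$. Write $\bar f(p)$ for the average of $f$ over the circle of Lemma \ref{lem:flow} through $p$. Irrational rotations are equidistributed, so the averages of $f$ along the orbits of $\sigma_\gamma$ converge to $\bar f$ almost everywhere. Hence $\int f\,d\mu=\int\bar f\,d\mu$. The function $\bar f$ does not change if $f$ is composed with the real flow of $\xi_\gamma$. So $\mu$ is invariant under this flow, for every $\gamma$.

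The vector fields $\xi_\gamma$ span the tangent spaces of $L$. In local coordinates, each partial derivative of the distribution $\mu$ is therefore a smooth multiple of $\mu$. Hence $\mu$ is a smooth density. It vanishes nowhere, because the flows act transitively on $L$. The ratio of two such densities is invariant under the flows and hence constant. \qed

\begin{rema}
The flows are Hamiltonian, as recalled in Subsection \ref{sec:coideal}. So the density in Theorem \ref{thm:real}.2) is a multiple of the Liouville measure of $L$.
\end{rema}

\section{The isomonodromy equations}\label{sec:iso}
In this section $\gfrak=\slfrak_n(\C)$ with $n\ge3$.

\subsection{The Stokes map}
Let $\cT$ be the space of $n$-tuples of distinct complex numbers and let $\widetilde\cT$ be its universal cover. Let $\cO\subset\sofrak_n(\C)$ be a nonresonant adjoint orbit. The equations \eqref{eq:iso} express that the Stokes matrix of the operator $d/d\zeta-t-V/\zeta$ does not depend on $t$. Taking this Stokes matrix defines a holomorphic map
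\begin{align*}
  \nu:\widetilde\cT\times\cO\rightarrow U,\qquad (t,V)\mapsto\nu_t(V).
\end{align*}
We use the following standard facts, see \cite{JMU81}, \cite{Mal83}, \cite[Lecture 3 and Appendix F]{Dub96}, \cite{Boa01}.
\begin{enumerate}
\item[(S1)] The image of $\nu$ lies in one leaf $\cL$, and each $\nu_t:\cO\rightarrow\cL$ is an open embedding.
\item[(S2)] Every nonempty fibre of $\nu$ is the graph of a solution of \eqref{eq:iso}, defined on the complement of a hypersurface in $\widetilde\cT$. In particular the fibres are connected.
\item[(S3)] Under $\nu$, the deck transformations of $\widetilde\cT$ correspond to the action of the pure braid group, up to elements of $M$.
\end{enumerate}
Nonresonance enters in (S1). It ensures that the monodromy at $\zeta=0$ has a unique logarithm with the spectrum of $V$, so that $\nu_t$ is injective. Moreover, the Stokes matrix is congruent to $\exp(\pm\pi iV)$. The isometry group of this form is the centralizer of $V$ in $O_n(\C)$, and so $\dim\cL=\dim\cO$ by Proposition \ref{prop:leaf}.

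\subsection{The proof of Theorem \ref{thm:trans}}
Let $d$ be the transcendence degree, and assume that $d>0$. The Zariski closure $\cZ\subseteq\cT\times\cO$ of the graph of $V$ is irreducible of dimension $n+d$. The algebraic vector fields which define \eqref{eq:iso} are tangent to $\cZ$. By (S2) the preimage of $\cZ$ in $\widetilde\cT\times\cO$ has the form $\nu^{-1}(Y)$ for a subset $Y$ of the open set $\cL^\circ=\mathrm{im}\,\nu\subseteq\cL$.

Let $\cZ_t$ denote the fibre of $\cZ$ over the image of $t$ in $\cT$. Then
\begin{align}\label{eq:Yt}
  Y\cap\nu_t(\cO)=\nu_t(\cZ_t)\qquad\mbox{for all $t\in\widetilde\cT$.}
\end{align}
By (S1), the set $Y$ is therefore closed analytic in $\cL^\circ$, of pure dimension $d$. It is invariant under the deck transformations.

Choose a point in each of the countably many irreducible components of $Y$. By (S2) there is a $t$ such that $\nu_t(\cO)$ contains all these points. The algebraic variety $\cZ_t$ has finitely many components. So \eqref{eq:Yt} shows that $Y$ has finitely many components, and that each of them has an open subset biholomorphic to a smooth connected algebraic variety. Let $Y_0$ be a component which contains the Stokes matrix of the given solution, and let $\Sigma$ be its smooth locus. By (S3), some positive power of each $\sigma_\gamma$ preserves $Y_0$.

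We claim that $\Sigma$ is saturated. Let $x_\gamma$ be nonconstant on $\Sigma$. Bounded holomorphic functions on a smooth connected algebraic variety are constant. The set $\C\setminus[-2,2]$ embeds in the unit disc by $z+z^{-1}\mapsto z$. Hence $x_\gamma$ takes a value in $[-2,2]$ on $\Sigma$. As $x_\gamma$ is an open map on $\Sigma$, it takes uncountably many values in $(-2,2)\setminus\cR$.

Let $p\in\Sigma$ be a point with such a value. The orbit of $p$ under a positive power of $\sigma_\gamma$ is dense in the circle of Lemma \ref{lem:flow} through $p$. Since $Y_0$ is closed in $\cL^\circ$, it contains an arc of this circle around $p$. So $\xi_\gamma(p)$ is tangent to $\Sigma$. The locus of tangency is thus an analytic subset of $\Sigma$ which contains uncountably many nonempty level sets of $x_\gamma$. A proper analytic subset has only countably many components, so this locus is all of $\Sigma$. This proves the claim.

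The Zariski closure of $\Sigma$ contains the Stokes matrix of $V$, which is indecomposable. By Proposition \ref{prop:key} all $\xi_\gamma$ are tangent to $\Sigma$. Proposition \ref{prop:leaf} now gives $d=\dim\cL=\dim\cO$. \qed

\end{document}
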